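\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\A{\mathcal A}
\def\K{\mathcal K}
\def\N{\mathcal N}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Type I ancient solutions of the Ricci flow]
{Finite dimensionality of the space of Type I ancient solutions of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Type I ancient solutions of the Ricci flow depend on finitely many parameters. In dimension $n$, the $\kappa$-non-collapsed solutions with $|Rm|\le D/|t|$ form a compact space of box-counting dimension at most $C(n)D^n$. The same bound holds for the Hausdorff dimension of the space of all solutions with this curvature bound on closed manifolds, collapsed or not. We need no sign condition on the curvature and no hypothesis on the backward limit. As a consequence, each of these solutions, and in particular each gradient shrinking soliton with bounded curvature, is determined up to covering by $C(n)D^n$ numbers computed from the curvature at a single point.
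\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a complete solution of the Ricci flow
\begin{equation}\label{rf}
\partial_t g(t)=-2Ric_{g(t)}
\end{equation}
on a connected manifold $M$ of dimension $n\ge2$. The solution is ancient if its time interval is unbounded below. Every dilation limit of a singularity is ancient, so it is a basic problem to understand how many ancient solutions there are. By G. Perelman \cite{perelman}, the limits of a Type I singularity on a closed manifold satisfy the two conditions below.

\begin{definition}
Let $D\ge1$. An ancient solution is of Type I with constant $D$ if, after a translation in time,
\begin{equation}\label{typeI}
|Rm|(x,t)\le \frac{D}{|t|}.
\end{equation}
We denote by $\A(D)$ the set of isometry classes of pointed solutions $X=(M,g(t),p)$, $t\in(-\infty,-D]$, which satisfy \eqref{typeI}. The subset where $M$ is closed is denoted by $\A_c(D)$.
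\end{definition}

Since \eqref{typeI} is scale invariant, the choice of the final time $-D$ is only a normalization. It makes $|Rm|\le1$.

\begin{definition}
For $\kappa>0$, let $\A(D,\kappa)\subset\A(D)$ consist of the solutions such that $|B(x,r,t)|_t\ge\kappa r^n$ for all $(x,t)$, where $r=(|t|/D)^{1/2}$. This holds if the solution is $\kappa$-non-collapsed on all scales.
\end{definition}

X. Cao and Q. S. Zhang \cite{cz} proved that a non-flat Type I $\kappa$-solution has a backward limit which is a non-flat gradient shrinking soliton; see also A. Naber \cite{naber}. This tells us where such a solution starts. It does not tell us how many starting points there are, or how many solutions leave each of them. When the curvature operator is nonnegative, the non-collapsed Type I solutions are locally symmetric \cite{ni,lr}. Without a sign condition there are many more, since ancient solutions leave every dynamically unstable compact soliton \cite{kroncke}. There are also collapsed examples on closed manifolds \cite{bkn}. No classification is known in dimension four or higher, even of the solitons.

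In this paper we show that all these solutions together form a finite dimensional space. To measure it, we put
\begin{equation}\label{dist}
\dist(X,X')=\int_0^\infty e^{-r}\min\{1,d_{GH}(\bar B(p,r),\bar B(p',r))\}\,dr,
\end{equation}
where $d_{GH}$ is the pointed Gromov--Hausdorff distance and the balls are taken at the final time. By backward uniqueness this is a metric on $\A(D)$. Recall that a set has (upper) box dimension at most $d$ if, for each $d'>d$ and all small $\epsilon$, it can be covered by $\epsilon^{-d'}$ balls of radius $\epsilon$.

Our main result, Theorem \ref{main}, says that \emph{$\A(D,\kappa)$ has box dimension at most $C(n)D^n$, and $\A_c(D)$ has Hausdorff dimension at most $C(n)D^n$.} The bound depends neither on $\kappa$ nor on the topology. Theorem \ref{jets} makes the parameters concrete: \emph{there are at most $C(n)D^n$ linear functionals of $Rm,\nabla Rm,\nabla^2Rm,\dots$ at the base point whose values determine the solution up to covering.} The backward limit may be non-compact with arbitrary ends, and we do not need it to be unique.

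These results are nonlinear counterparts of the dimension bounds for harmonic functions and ancient caloric functions of polynomial growth, due to T. Colding and W. Minicozzi \cite{cm1,cm2} and to F. Lin and Q. S. Zhang \cite{lz}. The Type I constant plays the role of the degree. The scheme of the proof comes from dissipative equations, where an invariant set has finite dimension if the evolution takes each small ball into boundedly many balls of half the radius. This idea goes back to J. Mallet-Paret \cite{mp}, O. Ladyzhenskaya \cite{lady} and R. Ma\~n\'e \cite{mane}.

Here there is no fixed manifold and no fixed gauge, and on a non-compact manifold parabolic smoothing gives no compactness. We compare two solutions only on the region where they are close, with a polynomial weight whose degree is a large multiple of $D$. Far from the base point, the dilation then gains more than the curvature can lose. Near the base point, R. Bamler's estimates for the entropy of the conjugate heat kernel \cite{bam1} show that only $C(n)D^n$ numbers are needed to record the difference, however collapsed the solution is. Weighted estimates for the difference of two Ricci flows were used earlier, for another purpose, by Bamler and B. Kleiner \cite{bk}.

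The paper is arranged as follows. Section 2 contains the weighted estimate for the difference of two solutions. In Section 3 we turn it into two covering estimates, one forward and one backward in time. The second replaces non-collapsing when the manifold is closed. In Section 4 we prove the main theorems and apply them to solitons and to Type I singularities. Section 5 states the known results that we use.

Our notation is the following. We write $d(x,y,t)$ for the distance, $B(x,r,t)$ for a ball and $|\cdot|_t$ for the volume at time $t$. When the time is omitted it is the final time $-D$, and $\diam X$ is the diameter at that time. For a tensor $h$ we put $|h|_j=\sum_{i\le j}|\nabla^ih|$, a function on $M$. The letters $c$ and $C$ denote positive constants which depend only on $n$, unless we say otherwise.

The closest earlier results concern solutions whose backward limit is one fixed smooth compact soliton. K. Choi and Y. Lai \cite{cl} parametrized the exponentially convergent ones, and Y. Li \cite{li} parametrized a principal class of slowly convergent ones; see \cite{chm} for gradient flows on closed manifolds. The non-compact case is named as a direction for future work in \cite{li}. In their setting these results are more precise than ours, since we do not say which values of the parameters occur. We also do not treat Type II solutions, or Type I solutions which are both non-compact and collapsed.

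\section{Difference of two solutions with no injectivity radius assumptions}

In this section we show that two solutions which are close at one time remain close, in a smoother sense, a definite time later. Fix $L\ge1$ and put
\[
w(r)=\max\{1,r/L\}^L .
\]
The function $\log w$ is $1$-Lipschitz for every $L$, and for this reason no constant in this section depends on $L$ or $D$. Let $\eta,\theta\in(0,1/100)$ be dimensional constants, to be chosen in Theorem \ref{gauge}. Set
\[
\lambda=(1+\theta/D)^{1/2},\qquad t_0=-\lambda^2D=-D-\theta,\qquad t_1=-D .
\]
For $X=(M,g(t),p)$ we define its backward dilation by
\[
SX=(M,\lambda^{-2}g(\lambda^2t),p),\qquad t\le -D.
\]
The final metric of $SX$ is $\lambda^{-2}g(t_0)$. The map $S$ takes $\A(D)$ into itself, and likewise $\A(D,\kappa)$.

\begin{definition}\label{close}
Let $0<\delta<\eta$ and $X,X'\in\A(D)$, and put $\omega=w(d(p,\cdot))$ on $M$. We say that $X'$ is $\delta$-close to $X$ if there is a diffeomorphism $F$ from $\{\delta\omega<\eta\}$ onto an open subset of $M'$ such that, at the final time,
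\[
|F^*g'-g|_3\le\delta\omega,\qquad d(F(p),p')\le\delta .
\]
\end{definition}

The result of this section is the following.

\begin{theorem}\label{gauge}
There are constants $\eta,\theta,\eta_1>0$ and $1\le C_0\le C_1\le\cdots$, depending only on $n$ and the index, with $C_4\eta_1\le1/100$, such that the following holds. Let $\delta\le\eta_1/10$, and suppose that $SX'$ is $\delta$-close to $SX$. Put
\[
\hat\omega=w(d(p,\cdot)/\lambda),\qquad U=\{\delta\hat\omega<\eta_1\}\subset M .
\]
Then there are a diffeomorphism $G$ from $U$ onto an open subset of $M'$ and a point $q\in U$ such that, at the final time,
\begin{equation}\label{gaugeest}
|G^*g'-g|_j\le C_j\delta\hat\omega\quad(j\ge0),\qquad G(q)=p',\qquad d(p,q)\le C_0\delta .
\end{equation}
\end{theorem}

\begin{proof}
All local estimates are made on the local covers described in Section 5, so they do not involve the injectivity radius. Put $\omega_0=w(d(p,\cdot,t_0)/\lambda)$. Since $\lambda\ge1$, the hypothesis gives an embedding $F$ of $\Omega=\{\delta\omega_0<\eta\}$ such that, at time $t_0$,
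\[
|F^*g'-g|_3\le\delta\omega_0,\qquad d(F(p),p',t_0)\le2\delta .
\]

\medskip\noindent{\bf Step 1.} We extend $F^*g'(t)$ to all of $M$. Let $k(t)=F^*g'(t)-g(t)$, so that $\partial_tk=2Ric_g-2F^*Ric_{g'}$. The first $j$ covariant derivatives of $F^*Ric_{g'}$ with respect to $g$ are expressed through those with respect to $F^*g'$ and through $\nabla^ik$, $i\le j$. Hence, by \eqref{shi},
\begin{equation}\label{ode}
|\partial_tk|_j+\bigl|\partial_t|k|_j\bigr|\le C\qquad\text{as long as } |k|_j\le\tfrac12,\quad j\le4 .
\end{equation}
We require $3C\theta\le\eta$ for this constant $C$. Then $|k|_3\le2\eta$ on $\Omega\times[t_0,t_1]$.

Average the $1$-Lipschitz function $\log\omega_0$ over balls of radius $1/2$ in the tangent spaces, using the exponential map of $g(t_0)$ and a smooth radial kernel. This gives a smooth function $\rho$ with
\[
|\rho-\log\omega_0|\le1,\qquad |\nabla^j\rho|\le C\quad(1\le j\le3).
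\]
Composing $\rho+\log(\delta/\eta)$ with a fixed cut-off function, we get $\chi:M\to[0,1]$ with $|\chi|_3\le C$, such that $\chi=1$ where $\delta\omega_0\le e^{-5}\eta$ and $\chi=0$ where $\delta\omega_0\ge e^{-1}\eta$. Define
\[
\tilde g=g+\chi k,\qquad E=\partial_t\tilde g+2Ric_{\tilde g}.
\]
Then $|\tilde g-g|_3\le C\eta$ and $|\partial_t\tilde g|_3\le C$. Moreover
\[
E=2\chi(Ric_g-Ric_{g+k})+2(Ric_{g+\chi k}-Ric_g),
\]
so $|E|\le C\eta$. Since $E=0$ where $\delta\omega_0<e^{-5}\eta$, it follows that
\begin{equation}\label{source}
|E|\le C\delta\omega_0\quad\text{on } M\times[t_0,t_1].
\end{equation}

\medskip\noindent{\bf Step 2.} Next we fix the gauge. We solve the harmonic map heat flow
\[
\varphi_t:(M,\tilde g(t))\to(M,g(t)),\qquad\varphi_{t_0}=\mathrm{id}.
\]
Write $\varphi_t(x)=\exp_x\xi(x,t)$, with the exponential map and the connection of $g(t_0)$. The equation becomes the semilinear system
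\[
\partial_t\xi-\tilde g^{ab}\nabla_a\nabla_b\xi=Q(x,t,\xi,\nabla\xi),\qquad\xi(\cdot,t_0)=0 .
\]
By Step 1, $Q$ is bounded and Lipschitz in $(\xi,\nabla\xi)$, with dimensional constants, when $|\xi|_1\le c$. The linear equation with a bounded right hand side $f$ has a solution with $\sup|\xi|_1\le C\sqrt\theta\sup|f|$. So, for small $\theta$, the contraction principle gives a solution on $[t_0,t_1]$ with $|\xi|_1\le C\sqrt\theta\le\eta$. It is smooth by parabolic regularity.

Each $\varphi_t$ is locally $(1+C\eta)$-bi-Lipschitz, and hence a covering map of the complete manifold $M$. Being homotopic to the identity, it is a diffeomorphism. Put
\[
\hat g=(\varphi_t)_*\tilde g,\qquad h=\hat g-g,\qquad\hat E=(\varphi_t)_*E .
\]
Then $|h|\le C\eta$. We have $\partial_t\varphi_t=-W\circ\varphi_t$, where $W^m=\hat g^{ab}(\hat\Gamma^m_{ab}-\Gamma^m_{ab})$, and $\partial_t\hat g=-2Ric_{\hat g}+\mathcal L_W\hat g+\hat E$. Thus $h$ solves the Ricci--DeTurck equation with a source,
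\begin{equation}\label{rdt}
Ph:=\partial_th-\hat g^{ab}\nabla_a\nabla_bh=Rm*h+\nabla h*\nabla h+\hat E .
\end{equation}
Here $\nabla$ and $Rm$ belong to $g(t)$, and the coefficients of the contractions are bounded smooth functions of $h$. We now fix $\eta$ small enough for the above, for the next inequality and for Theorem \ref{interior}. Then we fix $\theta$.

\medskip\noindent{\bf Step 3.} We estimate $h$. Since $\varphi_t$ moves points by less than $1$, \eqref{source} gives $|\hat E|\le C\delta e^\rho$. By \eqref{rdt},
\[
P|h|^2\le-(2-C\eta)|\nabla h|^2+C|h|^2+2|h||\hat E|\le C|h|^2+C\delta^2e^{2\rho}.
\]
Also $|Pe^{2\rho}|\le Ce^{2\rho}$. Hence, for a large dimensional constant $A$, the function
\[
u=|h|^2-A\delta^2e^{2\rho+A(t-t_0)}
\]
satisfies $Pu\le Cu$ and $u(\cdot,t_0)<0$. It is negative outside a compact set, because $h$ is bounded and $\rho$ is proper. The maximum principle yields $|h|\le C\delta\omega_0$.

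If $\delta\omega_0(x)\le e^{-8}\eta$, then $\hat E$ vanishes on $B(x,1,t_0)\times[t_0,t_1]$. Theorem \ref{interior} gives, at such points,
\begin{equation}\label{hder}
|\nabla^jh|(x,t)\le C(n,j)\,(t-t_0)^{-j/2}\,\delta\omega_0(x).
\end{equation}
By \eqref{distortion} we have $d(p,\cdot,t_0)\le d(p,\cdot,t_1)+C$, so $\omega_0\le C\hat\omega$. Therefore, if $\eta_1$ is small, \eqref{hder} holds on $U$, and $\chi=1$ on $\varphi_{t_1}^{-1}(U)$. The map $G=F\circ\varphi_{t_1}^{-1}$ satisfies $G^*g'-g=h$ on $U$ at time $t_1$. This proves the first estimate in \eqref{gaugeest}.

Finally, \eqref{hder} gives $|W|\le C\delta(t-t_0)^{-1/2}$ on $B(p,1,t_0)$. So $q_0=\varphi_{t_1}(p)$ satisfies $d(p,q_0)\le C\delta$, and $G(q_0)=F(p)$ lies within distance $C\delta$ of $p'$. For small $\eta_1$, the map $G$ is locally $2$-bi-Lipschitz on $B(p,1)\subset U$. Lifting a shortest geodesic from $G(q_0)$ to $p'$, we find $q$. None of the constants $C_j$ increases when $\eta_1$ is decreased, so we can arrange that $C_4\eta_1\le1/100$.
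\end{proof}

\section{Forward and backward covering estimates}

In this section we count the solutions which can be distinguished at precision $\delta$. Call a set of solutions \emph{$\delta$-small} if all its members are $\delta$-close to one of its members. For $Z\subset\A(D)$, let $N(Z,\delta)$ be the least number of $\delta$-small sets whose union is $Z$.

\begin{theorem}\label{cover}
There are constants $\Lambda$, $\delta_0$ and $C$, depending only on $n$, such that the following holds with $L=\Lambda D$, for every $Z\subset\A(D)$.

(a) Suppose that $\delta\le\delta_0/D$, or that $\delta\le\delta_0$ and all members of $Z$ have diameter at most $L$. Then
\[
N(Z,\delta/2)\le e^{CD^n}N(SZ,\delta).
\]

(b) Suppose that all members of $Z\cup SZ\cup S^2Z$ have diameter at most $L$. Then
\[
N(S^2Z,\delta_0)\le e^{CD^n}N(SZ,\delta_0).
\]
Moreover, we may take $\Lambda\ge2C_*+1$, where $C_*$ is the constant in \eqref{distortion}.
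\end{theorem}

The exponent $D^n$ comes from the next lemma. Volume comparison alone would give a bound exponential in $r$. The cancellation of the entropy in its proof is the one used by W. Jian and J. Song \cite{js}.

\begin{lemma}\label{net}
Let $X\in\A(D)$, $t\le-D$, $r\ge1$ and $0<\epsilon\le1$. Then each ball $B(x,r,t)$ has an $\epsilon$-dense subset with at most $C(r/\epsilon)^n$ points.
\end{lemma}

\begin{proof}
Let $\{y_a\}$ be a maximal $\epsilon$-separated subset. Take $s=c\epsilon\le\epsilon/2$, with $c$ so small that $R\le s^{-2}$ everywhere. The balls $B(y_a,s,t)$ are disjoint and lie in $B(x,2r,t)$. By Theorem \ref{nash}, the Nash entropy satisfies
\[
\N_{y_a,t}(s^2)\ge\N_{y_a,t}(4r^2)\ge\N_{x,t}(4r^2)-C .
\]
The volume bounds in the same theorem now give
\[
|B(y_a,s,t)|_t\ge c\,e^{\N_{x,t}(4r^2)}\epsilon^n,\qquad|B(x,2r,t)|_t\le C\,e^{\N_{x,t}(4r^2)}r^n ,
\]
and the lemma follows.
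\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
We choose a small constant $\epsilon$ and a large constant $\Lambda$, and then a small constant $\delta_0\le\eta_1/10$. Until they are fixed, $C$ does not depend on them. It suffices to treat the case where $SZ$ is $\delta$-small, with $\delta=\delta_0$ in part (b). So there is $X=(M,g,p)\in Z$ such that $SX'$ is $\delta$-close to $SX$ for every $X'\in Z$.

For each $X'\in Z$, let $G':U\to M'$ and $q'$ be given by Theorem \ref{gauge}, and put $h'=G'^*g'-g$. The domain $U$ is the same for all $X'$. It is the ball $B(p,r_U)$, where $\delta w(r_U/\lambda)=\eta_1$, and it contains $B(p,\lambda L+1)$. In Steps 1 to 3 everything is at the final time.

\medskip\noindent{\bf Step 1.} We divide $Z$ into classes. By Lemma \ref{net}, the ball $B(p,\lambda L)$ has an $\epsilon$-dense subset $\{x_a\}$ with at most $C(\Lambda D/\epsilon)^n$ points. On this ball $\hat\omega=1$. So the components of the tensors
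\[
\delta^{-1}\nabla^jh'(x_a),\qquad 0\le j\le3,
\]
in fixed orthonormal frames lie in $[-C_3,C_3]$. Divide this interval into pieces of length at most $\epsilon$. By volume comparison, we can also divide $\bar B(p,C_0\delta)$ into at most $(C/\epsilon)^n$ pieces of diameter at most $\epsilon\delta$.

Put two solutions in the same class if each of the above components, and also the point $q'$, falls in the same piece for both. The number of classes is at most
\begin{equation}\label{classes}
(C/\epsilon)^{C(\Lambda D/\epsilon)^n}.
\end{equation}

\medskip\noindent{\bf Step 2.} Let $X'$ and $X''$ be in the same class, and put $\omega=w(d(p,\cdot))$. Join a point of $B(p,\lambda L)$ to a nearest $x_a$ and use \eqref{gaugeest} with $j=4$. This gives
\[
|h'-h''|_3\le C\epsilon\delta\quad\text{on }B(p,\lambda L).
\]
On the rest of $U$ we have $\omega=\lambda^L\hat\omega$, and
\[
\lambda^L=(1+\theta/D)^{\Lambda D/2}\ge2^{\theta\Lambda/2}.
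\]
There we simply use $|h'-h''|_3\le2C_3\delta\hat\omega$. Altogether,
\begin{equation}\label{gain}
|h'-h''|_3\le\beta\delta\omega\quad\text{on }U,\qquad\beta=C(\epsilon+2^{-\theta\Lambda/2}).
\end{equation}
This is where the dilation is used: $\beta$ can be made as small as we wish, uniformly in $D$.

\medskip\noindent{\bf Step 3.} We show that $X'$ is $\delta/2$-close to $X''$. Put $\omega''=w(d(p'',\cdot))$ on $M''$. We claim that
\begin{equation}\label{weights}
\omega''\circ G''\ge\omega/15\quad\text{on }U,\qquad\{\delta\omega''/2<\eta\}\subset G''(U).
\end{equation}
If $\diam X\le L$, then $U=M$, $\omega=1$ and $G''$ is onto, so the claim is clear.

Otherwise $\delta\le\delta_0/D$, and we take $\delta_0$ so small that $C_0\delta\lambda L\le1$. Let $y\in M''$. Lift a shortest geodesic from $G''(p)$ to $y$ by $G''$, for as long as possible. Suppose that the lift reaches distance $r<r_U$ from $p$. Since $G''$ multiplies lengths by at least $1-C_0\delta\hat\omega$,
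\[
d(G''(p),y)\ge\int_0^r\bigl(1-C_0\delta w(s/\lambda)\bigr)ds
\ge r-C_0\delta\Bigl(\lambda L+\frac rLw(r/\lambda)\Bigr)
\ge r-1-\frac r{2L}.
\]
Also $d(p'',G''(p))\le2C_0\delta\le1$. Therefore
\[
\omega''(y)\ge e^{-2}\Bigl(1-\frac1{2L}\Bigr)^Lw(r)\ge\frac{w(r)}{15}.
\]
If the whole geodesic lifts, then $y=G''(x)$ for some $x\in U$, and we may take $r=d(p,x)$. If it does not, we may let $r\to r_U$, and then
\[
\omega''(y)\ge\frac{w(r_U)}{15}=\frac{\lambda^L\eta_1}{15\delta}\ge\frac{2\eta}{\delta},
\]
provided that $2^{\theta\Lambda/2}\ge30\eta/\eta_1$. In this case $\omega''(y)\ge w(r_U)/15\ge\sup_U\omega/15$ as well. This proves \eqref{weights}.

Now consider $\Psi=G'\circ(G'')^{-1}$ on $G''(U)$. We have
\[
(G'')^*(\Psi^*g'-g'')=h'-h''.
\]
Since $|h''|_3\le1/100$, the norms $|\cdot|_3$ defined by $g$ and by $g+h''$ agree up to a dimensional factor. By \eqref{gain} and \eqref{weights},
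\[
|\Psi^*g'-g''|_3\le C\beta\delta\omega''.
\]
Moreover $d(\Psi(p''),p')=d(G'(q''),G'(q'))\le2\epsilon\delta$. We fix $\epsilon\le1/4$ and $\Lambda\ge2C_*+1$ such that $C\beta\le1/2$ and $2^{\theta\Lambda/2}\ge30\eta/\eta_1$, and then we fix $\delta_0$. Each class is now $\delta/2$-small, and \eqref{classes} proves (a).

\medskip\noindent{\bf Step 4.} We prove (b). Here $U=M$, each $G'$ is a diffeomorphism onto $M'$, and $|h'|_4\le C_4\delta_0\le1/100$. Let $t_*=-\lambda^4D$, so that $0<t_1-t_*\le3\theta$. Applying \eqref{ode} backward in time, we see that
\[
k'=G'^*g'(t_*)-g(t_*)\quad\text{satisfies}\quad|k'|_4\le1/100+\eta .
\]
The diameter of $g(t_*)$ is at most $2L$. By Lemma \ref{net}, $(M,g(t_*))$ has an $\epsilon'\delta_0$-dense subset with at most $C(\epsilon')D^n$ points, where $\epsilon'>0$ is to be chosen.

Classify the members of $Z$ as in Step 1, by the values of $\nabla^jk'$, $j\le3$, on this subset and by the position of $q'$, all to precision $\epsilon'\delta_0$. There are at most $e^{C(\epsilon')D^n}$ classes. For $X'$ and $X''$ in one class, the bound on the fourth derivatives gives $|k'-k''|_3\le C\epsilon'\delta_0$ on $M$. So the diffeomorphism $\Psi=G'\circ(G'')^{-1}$ satisfies, at time $t_*$,
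\[
|\Psi^*g'-g''|_3\le C\epsilon'\delta_0,\qquad d(\Psi(p''),p',t_*)\le C\epsilon'\delta_0 .
\]
The final metric of $S^2X'$ is $\lambda^{-4}g'(t_*)$, and $\lambda^4\le4$. Hence $S^2X'$ is $\delta_0$-close to $S^2X''$ when $\epsilon'$ is a small dimensional constant.
\end{proof}

\section{Applications to Type I ancient solutions}

We now iterate Theorem \ref{cover}, starting in the far past. Throughout this section $L=\Lambda D$. For an integer $m\ge1$, let $\K_m\subset\A_c(D)$ consist of the solutions whose final metric has diameter at most $m$ and volume at least $1/m$. The union of the $\K_m$ is $\A_c(D)$. A member of $\K_m$ may well collapse as $t\to-\infty$.

\begin{lemma}\label{count}
Let $Z$ be a subset of $\A(D,\kappa)$ or of $\K_m$. There are $A,\delta_1>0$, which may depend on $Z$ and $D$, such that for all large $j$
\begin{equation}\label{countest}
N(Z,2^{-j}\delta_1)\le Ae^{CD^nj}.
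\end{equation}
\end{lemma}

\begin{proof}
By Hamilton's compactness theorem \cite{hcomp}, the sets $\A(D,\kappa)$ and $\K_m$ are compact in the pointed smooth topology. Given $\delta$, each of their points has a neighborhood in which any two solutions are $\delta$-close. Hence $N(\cdot,\delta)$ is bounded on the subsets of each of these sets.

\medskip\noindent{\bf Step 1.} Let $Z\subset\A(D,\kappa)$ and $\delta_1=\delta_0/D$. Since $S^jZ\subset\A(D,\kappa)$, we have $N(S^jZ,\delta_1)\le A$ for all $j$. Applying Theorem \ref{cover}(a) to $S^{j-1}Z,\dots,SZ,Z$ in turn, we get \eqref{countest}.

\medskip\noindent{\bf Step 2.} Let $Z\subset\K_m$ and $\delta_1=\delta_0$. Integrating \eqref{distortion} gives $d(x,y,t)\le d(x,y,-D)+2C_*(D|t|)^{1/2}$. Thus, for $X\in Z$,
\[
\diam S^jX\le\lambda^{-j}m+2C_*D .
\]
This is at most $L$ for all $j\ge j_0$, where $j_0$ depends on $n$, $m$ and $D$. The set $S^{j_0+1}Z$ lies in some $\K_{m'}$, so $N(S^{j_0+1}Z,\delta_0)$ is finite. By Theorem \ref{cover}(b) and induction,
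\[
N(S^jZ,\delta_0)\le Ae^{CD^nj}\qquad(j>j_0).
\]
Now apply Theorem \ref{cover}(a) to $S^iZ$, for $i=j-1,\dots,0$, with $\delta=2^{-(j-1-i)}\delta_0$. For $i\ge j_0$ the diameter hypothesis holds. For $i<j_0$ we have $\delta\le\delta_0/D$ once $j$ is large. This gives \eqref{countest}, with $C$ doubled.
\end{proof}

We come to the main theorem.

\begin{theorem}\label{main}
There is a constant $C=C(n)$ such that, for all $D\ge1$, the following holds with respect to the metric \eqref{dist}.

(a) For every $\kappa>0$, the space $\A(D,\kappa)$ is compact and has box dimension at most $CD^n$.

(b) The space $\A_c(D)$ is a countable union of compact sets of box dimension at most $CD^n$.

In particular, the space
\[
\A_*(D)=\A_c(D)\cup\bigcup_{\kappa>0}\A(D,\kappa)
\]
has Hausdorff dimension at most $CD^n$.
\end{theorem}

\begin{proof}
Compactness of $\A(D,\kappa)$ and $\K_m$ was noted above. By Lemma \ref{count}, it remains to show that
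\begin{equation}\label{lip}
\dist(X,X')\le C(n,D)\,\delta\quad\text{if $X'$ is $\delta$-close to $X$.}
\end{equation}
Let $r\ge1$ and $a=\delta w(10r)$. Suppose first that $a<\eta$. Then the embedding $F$ of Definition \ref{close} is defined on $B(p,10r)$, and there $|F^*g'-g|\le a$. By lifting geodesics we see that $F(B(p,10r))$ contains $B(p',6r)$. Hence $F$ changes distances between points of $B(p,2r)$ by at most $Car$. Since $d(F(p),p')\le\delta$, we obtain, for all $s\le r$,
\[
\min\{1,d_{GH}(\bar B(p,s),\bar B(p',s))\}\le C\delta\,r\,w(10r).
\]
If $a\ge\eta$, this inequality is trivial. We take $r=1+s$ and integrate against $e^{-s}$. As $w$ grows polynomially, \eqref{lip} follows.

So each of the compact sets is covered by $Ae^{CD^nj}$ balls of radius $C(n,D)2^{-j}$, and has box dimension at most $CD^n/\log2$. The Hausdorff dimension is at most the box dimension, and a bound for it passes to countable unions.
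\end{proof}

Next we exhibit the parameters. Let $e$ be an orthonormal frame at $p$ for the final metric of $X$. Given numbers $a_j>0$, let
\[
J(X,e)=\bigl(a_j\nabla^jRm(p,-D)\bigr)_{j\ge0}
\]
be the sequence of the components of these tensors in the frame $e$.

\begin{theorem}\label{jets}
There are numbers $a_j>0$, depending only on $n$ and $j$, for which $J$ takes values in $\ell^2$ and the following holds. For every $D\ge1$ there is a bounded linear map
\[
\Pi:\ell^2\to\mathbb R^N,\qquad N\le C(n)D^n,
\]
such that, whenever $X,X'\in\A_*(D)$ satisfy $\Pi J(X,e)=\Pi J(X',e')$, the universal covers of the two solutions are isometric as Ricci flows.
\end{theorem}

\begin{proof}
Suppose that $SX'$ is $\delta$-close to $SX$, with $\delta\le\eta_1/10$, and let $e'$ be a frame at $p'$. Take $G$ and $q$ from Theorem \ref{gauge}. Pull $e'$ back to $q$, orthonormalize it with respect to $g$, and transport it to $p$ along a shortest geodesic. By \eqref{gaugeest} and \eqref{shi}, the resulting frame $e$ satisfies
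\[
|\nabla^jRm'(e')-\nabla^jRm(e)|\le b_j\delta ,
\]
where $b_j$ depends only on $n$ and $j$. We enlarge $b_j$ so that it also bounds $|\nabla^jRm|$ and the Lipschitz constant of $e\mapsto\nabla^jRm(e)$ on the set of frames at $p$. Put $a_j=2^{-j}/b_j$. Then
\[
\|J(X',e')-J(X,e)\|\le2\delta ,
\]
and $J(X,\cdot)$ is a $2$-Lipschitz map on a copy of $O(n)$.

Let $Z$ be $\A(D,\kappa)$ or $\K_m$, and let $J(Z)$ be the set of all $J(X,e)$ with $X\in Z$. We have shown that $J(Z)$ is covered by $C\delta^{-n^2}N(SZ,\delta)$ balls of radius $C\delta$. Lemma \ref{count} applies to $SZ$. Hence the closure of $J(Z)$ is compact, with box dimension at most $CD^n+n^2$. The same is true of the increasing sequence of sets
\[
Y_m=\overline{J(\K_m)}\cup\overline{J(\A(D,1/m))}.
\]
Fix the least integer $N>2(CD^n+n^2)$. By Theorem \ref{projection}, one bounded linear map $\Pi:\ell^2\to\mathbb R^N$ is injective on every $Y_m$, and hence on their union.

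Thus $\Pi J(X,e)=\Pi J(X',e')$ implies that all covariant derivatives of the curvature agree at the base points. The final metrics then have the same Taylor series in normal coordinates. They are real analytic, so they are isometric near the base points. A local isometry between complete, simply connected, real analytic Riemannian manifolds extends to a global one. So the universal covers are isometric at the final time, and by backward uniqueness at all times.
\end{proof}

\begin{corollary}
(a) The flows generated by the complete solitons $Ric+\nabla^2f=\frac12g$ with $|Rm|\le D$ form a set of Hausdorff dimension at most $C(n)D^n$. Each such soliton metric is determined, up to covering, by $C(n)D^n$ numbers computed from its curvature at one point.

(b) Let $g(t)$, $t<T$, be a Ricci flow on a closed manifold with $|Rm|\le D/(T-t)$. The set of all pointed limits of the dilations $\tau_i^{-1}g(T+\tau_it)$, with $\tau_i\to0$ and arbitrary base points, has box dimension at most $C(n)D^n$.
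\end{corollary}

\begin{proof}
In (a), the flows satisfy \eqref{typeI}, and each is $\kappa$-non-collapsed for some $\kappa$ \cite{naber}. In (b), Perelman's no local collapsing theorem \cite{perelman} places all the limits in one space $\A(D,\kappa)$. Now apply Theorems \ref{main} and \ref{jets}.
\end{proof}

\begin{remark}
No bound independent of $D$ is possible. Already in dimension five, J. Koll\'ar \cite{kollar} constructed families of positive Einstein metrics of arbitrarily large dimension. We do not know whether the exponent $n$ is optimal.
\end{remark}

\begin{remark}
Theorem \ref{cover}(a) also holds for solutions which are non-compact and collapsed. What is missing in that case is an exponential bound in $j$ for $N(S^jZ,\delta_0/D)$.
\end{remark}

\section{Appendix}

Here we collect the known results used above. Let $X\in\A(D)$. Since $|Rm|\le1$ on an ancient interval, W.-X. Shi's estimates \cite{shi} give
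\begin{equation}\label{shi}
|\nabla^jRm|\le C(n,j).
\end{equation}
Consequently the exponential map at any point is a local diffeomorphism on the unit ball. In these coordinates the lifted metrics are uniformly equivalent to the Euclidean one, with bounded derivatives, on time intervals of length one. These balls are the local covers of Section 2. Linear parabolic estimates hold on them with dimensional constants.

By \cite[Lemma 8.3]{perelman}, there is $C_*=C_*(n)$ such that, for almost every $t$,
\begin{equation}\label{distortion}
\partial_td(x,y,t)\ge-C_*(D/|t|)^{1/2}.
\end{equation}
We also use three general facts about complete solutions with bounded curvature. Their time slices are real analytic in normal coordinates after the initial time \cite{kot2}. Two solutions which agree at one time agree at all earlier times \cite{kot1}. Ancient solutions have $R\ge0$ \cite{chen}.

The following interior estimate for the Ricci--DeTurck equation can be found in \cite[Appendix A]{bk}; see also \cite{shi,simon}.

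\begin{theorem}\label{interior}
There is $\epsilon_n>0$ with the following property. Let $X\in\A(D)$, and let $h$ solve \eqref{rdt} with $\hat E=0$ on $B(x,1,t_0)\times[t_0,t_1]$, where $t_1-t_0\le1$. If $|h|\le a\le\epsilon_n$ there, then
\[
|\nabla^jh|(x,t)\le C(n,j)\,a\,(t-t_0)^{-j/2}\qquad(t_0<t\le t_1).
\]
\end{theorem}

Write the conjugate heat kernel based at $(x,t)$, at time $t-\tau$, as $(4\pi\tau)^{-n/2}e^{-f}$. The pointed Nash entropy is
\[
\N_{x,t}(\tau)=\int_Mf\,(4\pi\tau)^{-n/2}e^{-f}\,d\mu_{g(t-\tau)}-\frac n2 .
\]
The next theorem combines \cite[Proposition 5.2 and Theorems 5.9, 6.1, 8.1]{bam1}. The extension to complete non-compact solutions is justified in \cite[Appendix A]{bam2}.

\begin{theorem}\label{nash}
On a complete ancient solution with bounded curvature, $\N_{x,t}(\tau)$ is non-increasing in $\tau$, and
\[
|\N_{x,t}(\tau)-\N_{y,t}(\tau)|\le\Bigl(\frac n{2\tau}\Bigr)^{1/2}d(x,y,t),\qquad
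|B(x,r,t)|_t\le C\,e^{\N_{x,t}(r^2)}r^n .
\]
If $R\le r^{-2}$ on $M\times[t-r^2,t]$, then also $|B(x,r,t)|_t\ge c\,e^{\N_{x,t}(r^2)}r^n$.
\end{theorem}

Finally we use the projection theorem of Ma\~n\'e \cite{mane}, in the form proved by B. Hunt and V. Kaloshin \cite{hk}.

\begin{theorem}\label{projection}
Let $Y$ be a compact subset of a Banach space with box dimension $d$, and let $N>2d$. Then the bounded linear maps to $\mathbb R^N$ which are injective on $Y$ form a prevalent set. A countable intersection of prevalent sets is prevalent, and in particular non-empty.
\end{theorem}

\end{document}
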